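\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bi}{\mathbf i}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
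\newcommand{\dd}{\mathrm d}
\newcommand{\gep}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[The boundary Sine-Gordon model at the threshold]{The boundary Sine-Gordon model at and beyond the Kosterlitz--Thouless threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The boundary Sine-Gordon model is the law of a log-correlated Gaussian field $X$ on an interval, tilted by $\exp(\alpha\int:\!\cos(\beta X)\!:)$. Lacoin, Rhodes and Vargas constructed it for $\beta^2<2$, where only finitely many cumulants of the interaction diverge. We construct it at the threshold $\beta^2=2$, for every $\alpha\in\R$ and with Wick ordering as the only renormalization of the coupling. The limit is not Gaussian, and the charge distribution of the associated log-gas is given by a Fredholm determinant. The cutoff must be asymptotically scale invariant, but neither the covariance nor the activity has to be translation invariant. The proof uses no expansion. We write the gas as a mixture of determinantal gases in a random environment, show by an entropy argument that this environment is ergodic at every activity, and homogenize a random Cauchy matrix. For the scale invariant cutoff and an activity bounded below we also treat $\beta^2>2$, where the field freezes. In that case the ultraviolet limit thus exists for all $\alpha$ and $\beta$.
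\end{abstract}

\maketitle

\section{Introduction}

\subsection{The log-gas and its Sine-Gordon representation}
Let $I=[0,1]$. We identify a configuration of charges $\lambda_i=\pm1$ at points $x_i\in I$ with the measure $\nu=\sum_i\lambda_i\delta_{x_i}$, and write $q=\nu(I)$ for its total charge. Given a bounded function $v\ge0$, define a measure on configurations by
\[
\int F\,\dd\Pi_v=\sum_{n\ge0}\frac1{n!}\sum_{\lambda\in\{\pm1\}^n}\int_{I^n}F(\nu)\prod_{i=1}^n\frac{v(x_i)}2\,\dd x_i .
\]
For a continuous positive semidefinite kernel $K$, let $\bP[K,v]$ be the probability measure proportional to $e^{-K(\nu,\nu)}\Pi_v(\dd\nu)$, where $K(\nu,\nu)=\iint K\,\dd\nu\,\dd\nu$. If $\varphi$ is a centered Gaussian field with covariance $2K$, expanding the exponential gives
\begin{equation}\label{SG}
\int e^{\bi\langle\theta,\nu\rangle-K(\nu,\nu)}\,\Pi_v(\dd\nu)=\E\exp\Big(\int_I v\cos(\varphi+\theta)\,\dd x\Big).
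\end{equation}
The boundary Sine-Gordon model corresponds to $\varphi=\beta X_t$, where $X_t$ is a regularization at distance $\gep=e^{-t}$ of a field with covariance $-\ln|x-y|+O(1)$, and to an intensity $v$ of order $\gep^{-\beta^2/2}$. The ultraviolet problem is to let $t\to\infty$, both in the gas and in the tilted law of the field.

\subsection{Renormalization below and at the threshold}
Neutral clusters of $2n$ particles with diameter $\gep$ contribute a term of order $\gep^{2n-1-n\beta^2}$ to the free energy. When $\beta^2<2$, finitely many of these terms diverge. Lacoin, Rhodes and Vargas \cite{LRV} subtracted them and proved that the tilted laws and the charge distribution converge, for every activity. Vihko \cite{Vihko} added analyticity and the massless limit in the same range. In two dimensions, a long line of work starting with \cite{Fro} has now covered the whole subcritical range. We refer to Pelai\v c \cite{Pel}, and to Bonnefont, Rajam\"aki and Vargas \cite{BRV}, who extend the method of \cite{LRV}. The two-dimensional threshold is treated perturbatively in \cite{NP}. The preprint \cite{Bha} gives a construction there along a weak coupling trajectory on which the stiffness varies with the cutoff.

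In dimension one and at $\beta^2=2$, clusters of every size contribute at the same order $\gep^{-1}$. The divergence of infinitely many cumulants is taken in \cite{LRV} to rule out a limit. Physicists predict otherwise: the interaction should be exactly marginal, and should generate a line of boundary conformal field theories described by free fermions \cite{CKLM,PT}. Some lattice regularizations of the gas at this temperature are indeed solvable through Cauchy's determinant \cite{Gaudin,For}. The smooth cutoffs of \cite{LRV} destroy this structure. Since the coupling is dimensionless, there is also no small parameter at short distances unless $\alpha$ itself is small. We know of no published construction of the measure at $\beta^2=2$.

In this paper we prove that the limit exists at $\beta^2=2$ for every $\alpha$ (Theorem \ref{th:main}), and that it has the predicted fermionic form (Theorem \ref{th:gas}). Theorem \ref{th:super} deals with $\beta^2>2$, which is much easier.

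\section{Setup and results}

\subsection{Definitions and assumptions}
As in \cite{LRV}, let $K_t=\int_0^tQ_u\,\dd u$, where the $Q_u$ are positive semidefinite kernels on $I$ whose $C^2$ norms are locally bounded in $u$. Let $(X_t(x))$ be the centered Gaussian field with covariance $K_{s\wedge t}(x,y)$. We realize it on the canonical space $C(\R_+\times I)$, with law $\PP$ and filtration $(\cF_t)$. For a bounded measurable $g\ge0$, set
\[
M_t=\int_I\cos(\beta X_t(x))\,e^{\frac{\beta^2}2K_t(x,x)}g(x)\,\dd x,\qquad
\dd\PP_{\alpha,\beta,t}=\frac{e^{\alpha M_t}}{\E[e^{\alpha M_t}]}\,\dd\PP .
\]

We use the convention $\hat f(\xi)=\int f(x)e^{-\bi\xi x}\dd x$. Fix an even Schwartz function $Q$ with $\hat Q\ge0$ and $Q(0)=1$, the \emph{profile} of the cutoff, and put
\[
k_t(x)=-\ln|x|-\int_t^\infty Q(e^ux)\,\dd u,\qquad k=k_0 .
\]
The function $k$ is smooth because $k'(x)=(Q(x)-1)/x$, and $k_t(x)=t+k(e^tx)$. For a compactly supported signed measure $\rho$ of mass zero,
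\begin{equation}\label{spectral}
2k(\rho,\rho)=\frac1{2\pi}\int|\hat\rho|^2S\,\dd\xi,\qquad
S(\xi)=\frac2{|\xi|}\int_{|\xi|}^\infty\hat Q\ \underset{\xi\to0}\sim\ \frac{2\pi}{|\xi|}.
\end{equation}
We call a family $(K_t)$ of positive semidefinite kernels \emph{admissible} if
\begin{enumerate}
\item $K_t(x,y)=k_t(x-y)+h_t(x,y)$, where, for some $\sigma>2$, the $h_t$ belong to the Sobolev space $H^\sigma(I^2)$ and converge in it to a limit $h$;
\item the kernel $K=-\ln|x-y|+h$ satisfies $K(f,f)\ge c\|f\|^2_{H^{-1/2}(\R)}$ for some $c>0$ and all $f\in L^2(I)$.
\end{enumerate}

\begin{assumption}\label{ass}
For every $s\ge0$, the family $(K_t-K_s)_{t\ge s}$ is admissible.
\end{assumption}

\begin{remark}
The assumption holds for the scale invariant cutoff $Q_u(x,y)=Q(e^u(x-y))$ when $\int Q>0$. It still holds, with $\sigma<5/2$, if $Q_u$ is multiplied by $\exp(-me^{-2u})$, and if any smooth covariance is added to $Q_u$ for $u\le1$. This covers the two-dimensional massive free field restricted to $I$. Unlike \cite{LRV}, we require the shape of the cutoff to stabilize, because at the threshold it enters the description of the limit.
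\end{remark}

\subsection{Renormalization at the threshold}
No finite set of counterterms is available, so we normalize by the partition function itself.

\begin{theorem}\label{th:main}
Let $\beta^2=2$ and $\alpha\in\R$, and suppose that Assumption \ref{ass} holds. There is a probability measure $\PP_\alpha$ on $\cF_\infty$ such that, for every $s<\infty$,
\[
\lim_{t\to\infty}\ \sup_{A\in\cF_s}|\PP_{\alpha,\beta,t}(A)-\PP_\alpha(A)|=0 .
\]
On each $\cF_s$ it has a bounded positive density with respect to $\PP$. It is not Gaussian unless $\alpha g=0$ almost everywhere.
\end{theorem}

The corresponding gas is $\bP[K_t,e^tw_t]$ with $w_t(x)=|\alpha|g(x)e^{k(0)+h_t(x,x)}$. To describe its limit, let $\cH f(x)=\mathrm{p.v.}\int_If(y)(x-y)^{-1}\dd y$. For a bounded $p\ge0$ and a smooth real $\psi$, define operators on $L^2(I)$ and $L^2(I;\CC^2)$ by
\[
\cM_\psi=e^{\psi}\sqrt p\,\cH\sqrt p\,e^{-\psi},\qquad
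\cL_\psi=\begin{pmatrix}0&\cM_\psi\\-\cM_\psi^*&0\end{pmatrix}.
\]
The operator $\cL_\psi$ is bounded and skew-adjoint, and $\cL_\psi-\cL_0$ is trace class. With $e_j=(\sqrt p\,e^\psi x^j,0)$ and $q\ge0$, set
\begin{equation}\label{defD}
D_q(\psi)=\det\big((1+\cL_0)^{-1}(1+\cL_\psi)\big)\,
\det\big(\langle e_j,(1+\cL_\psi)^{-1}e_l\rangle\big)_{0\le j,l<q},
\end{equation}
and $D_{-q}(\psi)=D_q(-\psi)$.

\begin{theorem}\label{th:gas}
There is a continuous function $\Lambda:\R_+\to\R_+$, depending only on $Q$ and vanishing exactly at $0$, with the following property. Let $(K_t)$ be admissible, and let $w_t\ge0$ be bounded measurable functions converging uniformly to $w$. Then under $\bP[K_t,e^tw_t]$ the charge distribution $\nu$ converges in law in $H^{-r}(\R)$ for every $r>1$. The limit law is
\begin{equation}\label{limitlaw}
\frac1Z\,e^{-h(\nu,\nu)}\sum_{q\in\Z}\mathfrak m_q(\dd\nu),
\end{equation}
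where $Z$ is a normalizing constant and $\mathfrak m_q$ is a finite measure on distributions supported in $I$ with total charge $q$. It is characterized by
\[
\int e^{2\langle\psi,\nu\rangle}\,\mathfrak m_q(\dd\nu)=D_q(\psi)\quad\text{for all real polynomials }\psi,\qquad\text{with }p=\Lambda\circ w .
\]
\end{theorem}

Thus the cutoff and the activity affect the limit only through the local coupling $\Lambda(w(x))$.

\subsection{Beyond the threshold}
Set $\theta_\alpha=\pi$ if $\alpha<0$ and $\theta_\alpha=0$ otherwise. In the next statement $\|\cdot\|$ is the Cameron--Martin norm of the covariance $\beta^2K$ on $I$. It is equivalent to the norm of $H^{1/2}(I)$.

\begin{theorem}\label{th:super}
Let $\beta^2>2$, $\alpha\ne0$, $\inf g>0$ and $Q_u(x,y)=Q(e^u(x-y))$ with $\int Q>0$. Then the finite-dimensional distributions of $\PP_{\alpha,\beta,t}$ converge. More precisely, if $Y$ is a finite linear combination of the variables $X_s(x)$ and $\theta(x)=\lim_t\beta\E[YX_t(x)]$, then
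\[
\lim_{t\to\infty}\E_{\alpha,\beta,t}[e^Y]=e^{\frac12\E[Y^2]}\,
\frac{\sum_{n\in\Z}e^{-\frac12\|\theta+\theta_\alpha-2\pi n\|^2}}{\sum_{n\in\Z}e^{-\frac12\|\theta_\alpha-2\pi n\|^2}} .
\]
\end{theorem}

The limit is the Gaussian law conditioned on $\beta X_\infty$ being a constant in $\theta_\alpha+2\pi\Z$. For this cutoff and such $g$, the results of \cite{LRV} and Theorems \ref{th:main} and \ref{th:super} together give a limit for all $\alpha$ and $\beta$.

\begin{remark}
The function $\Lambda$ is defined by a cell problem, and we do not compute it. In particular we expect, but do not prove, that the field at $\beta^2=2$ is never frozen as in Theorem \ref{th:super}, however large $\alpha$ is.
\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:gen} contains a priori bounds, and a general criterion for the absence of phase coexistence in one dimension. The criterion is a version of the entropy-energy argument of Thouless \cite{Th,SS}. In Section \ref{sec:loc} we use it to show that the gas has an ergodic local limit at every activity. In Section \ref{sec:hom} we add auxiliary variables given which the gas is determinantal, and we homogenize the resulting matrix. G\"otze and Venker \cite{GV} represented a one-component log-gas with a smooth mean-field perturbation as a mixture of determinantal ensembles. Biskup and Spohn \cite{BS} combined a mixture of Gaussian fields with homogenization. Our homogenization argument adapts the div-curl lemma and stochastic two-scale convergence \cite{JKO,BMW} to the Hilbert transform. Sections \ref{sec:gas}, \ref{sec:main} and \ref{sec:super} prove the three theorems.

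\section{A priori bounds and a general uniqueness criterion}\label{sec:gen}

\subsection{Bounds from the Sine-Gordon representation}
Consider $\bP[K,v]$ with $v\le\bar v$, and let $\Psi(\theta)=\bE[e^{\bi\langle\theta,\nu\rangle}]$. Write $\langle\cdot\rangle$ for the expectation tilted by $\exp\int v\cos\varphi$, and set
\[
\|\theta\|_*^2=\langle\theta,(2K+\bar v^{-1})^{-1}\theta\rangle_{L^2(I)} .
\]
Bounds of the following type are classical \cite{Fro,FP}.

\begin{lemma}\label{lem:apriori}
\begin{enumerate}
\item The correlation functions of the gas are bounded by $\prod_i(v(x_i)/2)$. In particular $\bE\exp\sum_if(x_i)\le\exp\int v(e^f-1)$ for $f\ge0$.
\item If $(Y,\varphi)$ is centered Gaussian, then $\langle e^Y\rangle=e^{\E[Y^2]/2}\,\Psi(\E[Y\varphi(\cdot)])\le e^{\E[Y^2]/2}$.
\item We have $\Psi(\theta)\ge e^{-\|\theta\|_*^2/2}$. Hence $\bE[\langle\theta,\nu\rangle^2]\le\|\theta\|_*^2$ and $|\Psi(\theta)-\Psi(\theta')|\le\|\theta-\theta'\|_*$.
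\end{enumerate}
\end{lemma}

\begin{proof}
The correlation functions equal $\langle e^{\bi\sum_i\lambda_i\varphi(x_i)}\rangle\prod_i(v(x_i)/2)$, which gives (1). Item (2) follows from \eqref{SG} and the Cameron--Martin formula. For (3), put $f=(2K+\bar v^{-1})^{-1}\theta$, so that $\theta=2Kf+f/\bar v$. The tilted law is symmetric, so Jensen's inequality gives
\[
\Psi(\theta)=\Big\langle e^{\int\varphi f-K(f,f)+\int v[\cos(\varphi+f/\bar v)-\cos\varphi]}\Big\rangle
\ge e^{-K(f,f)-\|f\|_2^2/(2\bar v)}=e^{-\|\theta\|_*^2/2}.
\]
Expanding at $\theta=0$ gives the variance bound, which implies the Lipschitz bound.
\end{proof}

\begin{lemma}\label{lem:tight}
In the setting of Theorem \ref{th:gas}, $\|\theta\|_*\le C\|\theta\|_{H^{1/2}(I)}$ for all large $t$. Consequently $\nu$ is tight in $H^{-r}(\R)$ for $r>1$.
\end{lemma}

\begin{proof}
For $\rho$ supported in $I$ we have
\begin{equation}\label{hcont}
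|h(\rho,\rho)|\le C\|h\|_{H^\sigma}\|\rho\otimes\rho\|_{H^{-\sigma}}\le C\|h\|_{H^\sigma}\|\rho\|_{H^{-\sigma/2}}^2 .
\end{equation}
Applying this to $h-h_t$ gives
\[
K_t(f,f)\ge K(f,f)-e^{-t}\|Q\|_1\|f\|_2^2-o(1)\|f\|^2_{H^{-1/2}}.
\]
We may take $\bar v=Ce^t$, and $K_t$ is positive semidefinite. Hence $(2K_t+\bar v^{-1})(f,f)\ge c\|f\|_{H^{-1/2}}^2$, and the first claim follows by duality. It yields $\bE|\hat\nu(\xi)|^2\le C(1+|\xi|)$, so $\bE\|\nu\|^2_{H^{-r}}$ is bounded for each $r>1$. As $\nu$ is supported in $I$, tightness follows.
\end{proof}

\subsection{Absence of phase coexistence}
For a finite word $u$ in the letters $0,1$, let $|u|$ be its length and $\Sigma(u)$ its number of ones.

\begin{proposition}\label{prop:thouless}
Let $W$ be a positive function on nonempty words such that, for some $0\le\kappa<1/2$,
\begin{equation}\label{quasi}
W(u)W(u')\le W(uu')\le C|uu'|^\kappa\,W(u)W(u').
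\end{equation}
Then $\cP(s)=\lim_n\frac1n\ln\sum_{|u|=n}W(u)e^{s\Sigma(u)}$ is differentiable at $s=0$.
\end{proposition}

\begin{proof}
Take $m$ words of length $R\ge2$ and merge neighbors in pairs repeatedly. Round $j$ makes at most $2^{1-j}m$ merges, producing words of length at most $2^jR$. Therefore
\begin{equation}\label{boxes}
0\le\ln W(u^1\cdots u^m)-\sum_j\ln W(u^j)\le Cm\ln R .
\end{equation}
For a stationary law $\mu$ on $\{0,1\}^\Z$, let $e_n(\mu)=\int\ln W(u_1\cdots u_n)\dd\mu$ and $e(\mu)=\lim e_n(\mu)/n$. Iterating $e_{2n}\le2e_n+\kappa\ln(2n)+C$ gives
\begin{equation}\label{en}
ne(\mu)-\kappa\ln n-C\le e_n(\mu)\le ne(\mu).
\end{equation}
By \eqref{boxes}, $n^{-1}\ln W$ is uniformly within $O(R^{-1}\ln R)+o(1)$ of the Birkhoff average of $R^{-1}\ln W(u_1\cdots u_R)$. The variational principle for this finite-range potential \cite[Chapter 9]{Wal} gives, as $R\to\infty$,
\[
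\cP(s)=\max_\mu\big\{\mathrm{ent}(\mu)+e(\mu)+s\mu(u_1=1)\big\},
\]
where $\mathrm{ent}$ is the entropy per letter.

Suppose that $\cP$ is not differentiable at $0$. Limits of maximizers as $s\downarrow0$ and $s\uparrow0$ are maximizers at $s=0$ with different densities of ones. Almost every ergodic component of a maximizer is a maximizer. So there are ergodic maximizers $\mu^-,\mu^+$ with different densities.

Let $n=2^m$ and let $x$ be uniform in $\{0,\dots,n-1\}$. Given $x$, sample the first $x$ letters of a word $u$ from $\mu^-$, and independently the other $n-x$ from $\mu^+$. Call this conditional law $\mu_x$. Supermultiplicativity gives $Z_n:=\sum_{|u|=n}W(u)\le e^{n\cP(0)}$. Under $\mu^\pm$, the entropy of $j$ consecutive letters is at least $j\,\mathrm{ent}(\mu^\pm)$. With \eqref{en} and the lower bound in \eqref{quasi}, these facts show that the relative entropy of $\mu_x$ with respect to $W/Z_n$ is at most $2\kappa\ln n+C$. The mutual information of $x$ and $u$ is at most the average of these relative entropies, so it obeys the same bound.

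Now reveal the binary digits of $x$, starting with the most significant. Given the first $j$, the point $x$ is uniform in a known interval of length $2^{m-j}$. By the ergodic theorem, the number of ones in that interval locates $x$ up to $o(2^{m-j})$ in probability, as $m-j\to\infty$. It thus determines the next digit with an error probability tending to $0$. By the chain rule and Fano's inequality, the entropy of $x$ given $u$ is $o(m)$. The mutual information is therefore $(1-o(1))\ln n$, which contradicts $2\kappa<1$.
\end{proof}

\section{The local limit of the gas}\label{sec:loc}

\subsection{A reference gas}
Until the last step of Section \ref{sec:gas} we work with one convenient kernel. Fix a smooth probability density $f_0$ supported in $[3,4]$, and define
\begin{equation}\label{ref}
K^0_t(\nu,\nu)=k_t(\nu-qf_0,\nu-qf_0)+q^2=k_t(\nu,\nu)-2q\langle U_t,\nu\rangle+c_tq^2 .
\end{equation}
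Here $c_t$ converges to a constant $c_\infty$. The function $U_t=k_t*f_0$ converges in $C^\infty(I)$, faster than any power of $\gep=e^{-t}$, to a function $U$ which is holomorphic in $|z|<3$. The kernel $K_t^0$ is positive semidefinite by \eqref{spectral}. Its limit is the form $\frac12\int|\hat\nu-q\hat f_0|^2|\xi|^{-1}\dd\xi+q^2$, so the family is admissible. Let $\bP^0_t=\bP[K_t^0,e^tw_t]$.

In this section and the next we use the microscopic coordinate $y=x/\gep$, in which the intensity is $w_t(\gep y)$. We write $\tau_b\nu$ for the configuration seen from $b\in\Z$. Configurations carry the topology of vague convergence on $\R\times\{\pm1\}$.

\begin{proposition}\label{prop:local}
There is a weakly continuous family $(\bQ_w)_{w\ge0}$ of laws of configurations on $\R$, depending only on $Q$, with the following properties. Each $\bQ_w$ is stationary and ergodic under $\Z$, and invariant under $\nu\mapsto-\nu$. If $\nu$ has law $\bP_t^0$ and $x$ is an independent uniform point of $I$, then $(x,\tau_{\lfloor x/\gep\rfloor}\nu)$ converges in law to $\dd x\,\bQ_{w(x)}(\dd\nu)$.
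\end{proposition}

\subsection{Coding an observable by labels}
To apply Proposition \ref{prop:thouless}, we record a local observable in binary labels whose weights are positive on both sides of \eqref{SG}. Fix an integer $\ell\ge1$ and a bound $\bar w$ for all the intensities, and put $\delta=e^{-\bar w\ell}/4$. Cut the line into \emph{cells} $J$ of length $\ell$. Let $f$ be a function of the configuration in a cell, with $0\le f\le1$ and $f(-\nu)=f(\nu)$. Given $\nu$, label the cells independently, the label $u_J$ being $1$ with probability
\[
\pi_1(\nu_J)=2\delta\,\mathbf 1_{\{J\text{ is empty}\}}+\delta^2f(\nu_J)
\]
and $0$ with probability $\pi_0=1-\pi_1$. For $j=0,1$ put
\[
F_j(\varphi)=\int\pi_j(\nu_J)\,e^{\bi\langle\varphi,\nu_J\rangle}\,\Pi_w(\dd\nu_J).
\]
These functions are real and even. The mass of $\Pi_w$ on a cell is at most $1/(4\delta)$, so $|F_1-2\delta|\le\delta/4$. Moreover $F_0+F_1=\exp\int_Jw\cos\varphi\ge4\delta$. Thus $F_0,F_1\ge\delta$. If we display the dependence on the intensity, it follows that
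\begin{equation}\label{lip}
|\ln F^w_j(\varphi)-\ln F^{w'}_j(\varphi')|\le C\int_J\big(|\varphi-\varphi'|+|w-w'|\big).
\end{equation}
For a word $u$ written on consecutive cells and a random function $\Phi$, define
\begin{equation}\label{defW}
W[\Phi](u)=\E\prod_JF_{u_J}(\Phi)=\int\E\big[e^{\bi\langle\Phi,\nu\rangle}\big]\prod_J\pi_{u_J}(\nu_J)\,\Pi_w(\dd\nu).
\end{equation}
In the rest of this section, $\varphi$ is the centered Gaussian process with $\varphi(0)=0$, stationary increments and spectral density $S$, and $\vartheta$ is an independent uniform variable on $[-\pi,\pi]$. Then $\E e^{\bi\langle\varphi+\vartheta,\nu\rangle}=\mathbf 1_{\{q=0\}}e^{-k(\nu,\nu)}$. For a constant intensity $w$, put $W_w=W[\varphi+\vartheta]$. This weight does not depend on where the word is written.

\begin{lemma}\label{lem:cut}
The weight $W_w$ satisfies \eqref{quasi} with $\kappa=2/5$, uniformly in $w\le\bar w$.
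\end{lemma}

\subsection{Proof of Lemma \ref{lem:cut}}
Write $u$ to the left of $0$ and $u'$ to the right, and let $\nu_-,\nu_+$ be the two parts of the configuration. For the lower bound, restrict \eqref{defW} to neutral $\nu_-$ and $\nu_+$ and apply Jensen's inequality. The interaction $2k(\nu_-,\nu_+)$ has mean zero under the product measure, by the symmetry $\nu_+\mapsto-\nu_+$.

For the upper bound we add to $\varphi$ a field $\theta$ which decouples the two sides, and we estimate the cost of doing so. Let $N=\ell|uu'|$, $T=\ln N$ and $\mathsf e_r(y)=\sgn(y)e^{-r|y|}$. Let $\cW$ be a white noise of intensity $\dd r/r$ on $(0,1)$ and let $a$ be uniform on $[-\pi,\pi]$, independent of each other and of $(\varphi,\vartheta)$. Choose $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set $\theta=\theta_1+\theta_2$ with
\[
\theta_1=\sqrt2\int_{1/N}^1\mathsf e_r\,\cW(\dd r),\qquad
\theta_2(y)=\chi(y/N)\sgn(y)\Big(a+\sqrt2\int_0^{1/N}(e^{-r|y|}-1)\cW(\dd r)\Big).
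\]

\emph{Step 1: decoupling.} The averages over $\vartheta$ and $a$ force both $\nu_-$ and $\nu_+$ to be neutral. For such configurations,
\[
\E e^{\bi\langle\varphi+\vartheta+\theta,\nu\rangle}=\exp\Big(-k(\nu,\nu)-\int_0^1\langle\mathsf e_r,\nu\rangle^2\frac{\dd r}r\Big).
\]
The interaction between $\nu_-$ and $\nu_+$ in this exponent has, at distance $z$, the kernel
\[
2k(z)-2\int_0^1(e^{-rz}-1)\frac{\dd r}r=\mathrm{const}+O((1+z)^{-3}).
\]
The constant does not contribute, by neutrality.

Consider the probability measure on configurations with partition function $W[\varphi+\vartheta+\theta](uu')$. Under it, the product of the particle numbers in two distinct cells has bounded mean. Indeed, inserting this product replaces two factors $F_{u_J}\ge\delta$ by bounded functions, and the other factors are positive. So the interaction between the two sides has mean $O(1)$. By Jensen's inequality, deleting it decreases the partition function by at most a constant factor. We then drop the terms $\langle\mathsf e_r,\nu_\pm\rangle^2$ and obtain
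\begin{equation}\label{cut1}
W[\varphi+\vartheta+\theta](uu')\le C\,W_w(u)W_w(u').
\end{equation}

\emph{Step 2: the cost of a shift.} Let $\eta=1/10$ and
\[
\cD(\theta)=\frac1{8\pi^2}\int_{-1}^1|\xi|\,|\hat\theta(\xi)|^2\dd\xi .
\]
Choose an even Schwartz function $m$ with $0\le\hat m\le1$ and $\hat m=1$ near $0$. Half the squared Cameron--Martin norm of $m*\theta$, modulo constants, is $(4\pi)^{-1}\int|\hat m\hat\theta|^2/S$. By \eqref{spectral}, this is at most $(1+\eta)\cD(\theta)$ if the support of $\hat m$ is small enough. Condition on $\theta$ and replace it by $m*\theta$, using \eqref{lip}. Then apply the Cameron--Martin formula and Jensen's inequality. Since the $F_j$ are positive and even, this gives
\begin{equation}\label{cut2}
W[\varphi+\vartheta+\theta](uu')\ge W_w(uu')\,\E\exp\big(-(1+\eta)\cD(\theta)-C\|\theta-m*\theta\|_1\big).
\end{equation}

\emph{Step 3: a Gaussian estimate.} We have $\theta_2(y)=a\chi(y/N)\sgn(y)+\tilde\theta(y/N)$, where $\tilde\theta$ is a $C^1$ function supported in $[-2,2]$ whose law does not depend on $N$. The event $\{|a|\le1/T,\ \|\tilde\theta\|_{C^1}\le C\}$ is independent of $\theta_1$ and has probability at least $c/T$. On this event $\cD(\theta_2)\le C(1+a^2T)\le C$. Also $\|\theta_2-m*\theta_2\|_1\le C$ there, because $\theta_2$ has bounded total variation.

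The Fourier transform of $\mathsf e_r$ is $-2\bi\xi/(\xi^2+r^2)$. Put $\cW_r=\cW([1/N,r\wedge1])$, with $\cW_r=0$ for $r<1/N$. Integrating by parts in $r$ and using Jensen's inequality for the probability measure $2r\xi^2(\xi^2+r^2)^{-2}\dd r$, we get
\[
\cD(\theta_1)=\frac2{\pi^2}\int_0^1\Big(\int_0^\infty\cW_r\frac{2r\xi^2\,\dd r}{(\xi^2+r^2)^2}\Big)^2\frac{\dd\xi}\xi
\le\frac2{\pi^2}\int_0^\infty\frac{\cW_r^2\,\dd r}{r(1+r^2)}\le\frac2{\pi^2}\,\Xi .
\]
Here $\Xi=\int_0^TB_s^2\,\dd s+B_T^2$, and $B_s=\cW_{e^s/N}$ is a Brownian motion. With $\gamma=2(1+\eta)/\pi$, the classical formula for quadratic functionals of Brownian motion \cite[Chapter XI]{RY} reads
\[
\E e^{-\gamma^2\Xi/2}=(\cosh\gamma T+\gamma\sinh\gamma T)^{-1/2}\ge cN^{-(1+\eta)/\pi}.
\]
Since $1-\hat m$ vanishes near $0$, we have $|\mathsf e_r-m*\mathsf e_r|(y)\le C/(1+y^2)$ uniformly in $r\le1$. Hence $(\theta_1-m*\theta_1)(y)$ has standard deviation at most $C\sqrt T/(1+y^2)$. Tilting by $e^{-\gamma^2\Xi/2}$ gives a centered Gaussian law with smaller covariance. Under it, $\|\theta_1-m*\theta_1\|_1$ therefore has mean at most $C\sqrt T$.

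Finally, use $\cD(\theta)\le(1+\eta)\cD(\theta_1)+C\cD(\theta_2)$ and Jensen's inequality under the tilted law. The expectation in \eqref{cut2} is at least
\[
cT^{-1}e^{-C\sqrt T}N^{-(1+\eta)/\pi}\ge c'N^{-2/5}.
\]
Together with \eqref{cut1}, this proves the lemma. \qed

\subsection{Proof of Proposition \ref{prop:local}}
Let $\cP_w$ be the pressure associated with $W_w$. By Lemma \ref{lem:cut} and Proposition \ref{prop:thouless}, $\varrho(w)=\cP_w'(0)$ exists. It is continuous in $w$, because $\cP_w(s)$ is convex in $s$ and, by \eqref{lip}, continuous in $w$. Let $P_{w,R}$ be the law proportional to $W_w$ on words of length $R$. For $s>0$ put
\[
\gamma_{R,s}(w)=\frac1R\ln\sum_uP_{w,R}(u)\,e^{s|\Sigma(u)-R\varrho(w)|}\in[0,s].
\]
This function is continuous in $w$, and differentiability gives $\limsup_R\gamma_{R,s}(w)=o(s)$ as $s\to0$.

Group the cells into boxes $B$ of $R$ cells, with any integer offset, and label the boxes contained in $[0,1/\gep]$. Let $w_B$ be the average of $w(\gep\,\cdot)$ on $B$. The field with covariance $2K_t^0$ is $\varphi$ plus a random constant. Given $\varphi$, the law of this constant modulo $2\pi$ has a density bounded above and below, thanks to the term $q^2$ in \eqref{ref}. The incomplete boxes at the two ends contribute a bounded factor. So, up to factors bounded in $t$, the weight of a word under $\bP_t^0$ is $W[\varphi+\vartheta](u)$.

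By \eqref{lip} and Lebesgue differentiation, replacing the intensity by $w_B$ on each box changes this weight by a factor $e^{o(1/\gep)}$. The proof of Lemma \ref{lem:cut} did not use that the intensity is constant, so the bound \eqref{boxes} applies to these boxes. If there are $n$ of them, the law of the labels is thus at most
\[
e^{Cn\ln R+o(n)}\prod_BP_{w_B,R}(u_B).
\]
Jensen's inequality now gives
\[
\limsup_{t\to\infty}\frac1{n}\sum_B\bE_t^0\Big|\frac{\Sigma(u_B)}R-\varrho(w_B)\Big|
\le\frac1s\Big(\frac{C\ln R}R+\int_I\gamma_{R,s}(w(x))\,\dd x\Big).
\]
The right side vanishes when $R\to\infty$ and then $s\to0$.

The number $\Sigma(u_B)$ differs from $\sum_{J\subset B}\pi_1(\nu_J)$ by at most $\sqrt R$ in mean. Subtract the result for $f=0$ and average over the offsets. We obtain a continuous function $\varrho_f$ such that, with $b=\lfloor x/\gep\rfloor$,
\begin{equation}\label{LLN}
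\lim_{R\to\infty}\limsup_{t\to\infty}\int_I\bE_t^0\Big|\frac1R\sum_{j=0}^{R-1}f(\tau_{b+j\ell}\nu)-\varrho_f(w(x))\Big|\,\dd x=0 .
\end{equation}

Next let $f$ be bounded and odd. The function
\[
G_J(\Phi)=e^{-\int_Jw_t\cos\Phi}\int f(\nu_J)e^{\bi\langle\Phi,\nu_J\rangle}\Pi_{w_t}(\dd\nu_J)
\]
is bounded and purely imaginary, and $\bE_t^0[f(\nu_J)f(\nu_{J'})]=\langle G_JG_{J'}\rangle$ for $J\ne J'$. Hence
\[
\bE_t^0\Big(\sum_{J\subset B}f(\nu_J)\Big)^2\le\Big\langle\Big(\sum_{J\subset B}G_J\Big)^2\Big\rangle+CR\le CR .
\]
So \eqref{LLN} holds for odd $f$ with $\varrho_f=0$, and by linearity for every bounded $f$.

By Lemma \ref{lem:apriori}(1), the pair $(x,\tau_b\nu)$ is tight. Any subsequential limit is stationary given $x$. Apply \eqref{LLN} to a countable determining family of bounded continuous local functions. For almost every $x$, the ergodic averages of each such $f$ in the limit equal $\varrho_f(w(x))$ almost surely. The conditional law given $x$ is therefore ergodic, symmetric, and determined by $w(x)$. Constant intensities define $\bQ_w$ for every $w$. Its continuity follows from tightness and the continuity of the $\varrho_f$. \qed

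\section{A determinantal gas in a random environment}\label{sec:hom}

\subsection{Construction of the environment}
Sample $\nu$ from $\bP_t^0$, and add an independent Poisson process of intensity $w_t(\gep y)/2$ for each sign. We call the union $\cS=\{(y_i,\lambda_i)\}$ the set of \emph{sites}. Put $n_i=1$ if site $i$ belongs to $\nu$, and $n_i=0$ otherwise. Given $\cS$, each $n\in\{0,1\}^{\cS}$ has probability proportional to $e^{-K^0_t(\nu,\nu)}$.

We move the sites off the real axis in order to separate them. Let $b_i=\lfloor y_i\rfloor$, and let $N_b$ be the number of sites in the \emph{block} $[b,b+1)$. If $y_i$ is the $l$-th site of its block from the left, set
\[
\zeta_i=y_i+\bi\big(l/N_{b_i}+2\cdot\mathbf 1_{\{y_i-b_i\ge1/2\}}\big),\qquad z_i=\gep\zeta_i .
\]
Then $|\zeta_i-\zeta_j|\ge|b_i-b_j|/2$. Sites of ranks $l,l'$ in the same block $b$ are at distance at least $|l-l'|/N_b$. For $i\ne j$ define
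\[
\Gamma_{ij}=-2\lambda_i\lambda_j\big(k(y_i-y_j)+\ln|\zeta_i-\zeta_j|\big),\qquad\text{and}\qquad\Gamma_{ii}=\sum_{j\ne i}|\Gamma_{ij}| .
\]
Between different blocks $|\Gamma_{ij}|\le C|b_i-b_j|^{-2}$, and within a block $|\Gamma_{ij}|\le C+2\ln(N_b/|l-l'|)$. Since $\sum_{l\le N}\ln(N/l)\le N$, we get
\begin{equation}\label{Gbound}
\Gamma_{ii}\le C\sum_bN_b(1+|b-b_i|)^{-2}.
\end{equation}
The matrix $\Gamma$ is diagonally dominant, hence positive semidefinite. Given $(\cS,n)$, let $(G_i)$ be Gaussian with mean $\Gamma n$ and covariance $\Gamma$. Put
\[
a_i=\exp\big(G_i-\Gamma_{ii}/2-k(0)\big),\qquad A_b=\sum_{i:\,b_i=b}a_i .
\]
The \emph{environment} is $\omega=(y_i,\lambda_i,a_i)_{i\in\cS}$.

\begin{lemma}\label{lem:env}
\begin{enumerate}
\item Given $\omega$, the probability of $n$ is proportional to
\[
e^{-c_tq^2+2q\langle U_t,\nu\rangle}\prod_i(\gep a_i)^{n_i}\prod_{i<j}|z_i-z_j|^{2\lambda_i\lambda_jn_in_j}.
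\]
\item All moments of $N_b$ and $A_b$ are bounded uniformly in $b$ and $t$, by constants depending only on $Q$ and $\bar w$.
\item Proposition \ref{prop:local} holds for $\omega$, with limit laws $\hat\bQ_w$. Here the symmetry reverses the $\lambda_i$ and keeps the $y_i$ and $a_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $e^{-tq^2}=\gep^{q^2}$ and $2\sum_{i<j}\lambda_i\lambda_jn_in_j=q^2-\sum_in_i$. Hence
\[
e^{-k_t(\nu,\nu)}=e^{\frac12n\cdot\Gamma n}\prod_i\big(\gep e^{-k(0)-\Gamma_{ii}/2}\big)^{n_i}\prod_{i<j}|z_i-z_j|^{2\lambda_i\lambda_jn_in_j}.
\]
The conditional law of $G$ has density $e^{n\cdot G-\frac12n\cdot\Gamma n}$ with respect to the centered Gaussian law of covariance $\Gamma$. This proves (1).

The conditional mean of $a_i^m$ is at most $e^{C_m(1+\Gamma_{ii})}$. The right side of \eqref{Gbound} has all exponential moments by Lemma \ref{lem:apriori}(1). This proves (2).

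For (3), realize $G_i$ as $(\Gamma n)_i+\sum_{j\ne i}|\Gamma_{ij}|^{1/2}s_{ij}g_{ij}$. The $g_{ij}=g_{ji}$ are independent standard Gaussians, and $s_{ij}$ equals $1$ if $y_i<y_j$ and $\sgn\Gamma_{ij}$ otherwise. The same construction applied to $\bQ_w$ defines $\hat\bQ_w$. This law is a factor of the product of $\bQ_w$ with an i.i.d.\ sequence, so it is ergodic. It is symmetric because $\Gamma$ is unchanged when all signs are reversed. Truncating the sums at distance $R$ makes an error which tends to $0$ in probability as $R\to\infty$, uniformly in $t$ and in $w\le\bar w$. The truncated construction is local. It is almost surely continuous, since by Lemma \ref{lem:apriori}(1) the limiting sites are distinct and avoid $\frac12\Z$. Convergence and continuity in $w$ follow.
\end{proof}

\subsection{Homogenization}
Let $c_{ij}=(\zeta_i-\zeta_j)^{-1}$ if $(\lambda_i,\lambda_j)=(+,-)$, let $c_{ij}=(\bar\zeta_i-\bar\zeta_j)^{-1}$ if $(\lambda_i,\lambda_j)=(-,+)$, and let $c_{ij}=0$ otherwise. The matrix $L_{ij}=\sqrt{a_ia_j}\,c_{ij}$ is skew-adjoint on $\ell^2(\cS)$. For $\chi=(\chi^+,\chi^-)\in C(I;\CC^2)$, put $(\cJ\chi)_i=\sqrt{\gep a_i}\,\chi^{\lambda_i}(\gep b_i)$.

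\begin{proposition}\label{prop:hom}
There is a continuous $\Lambda:\R_+\to\R_+$, depending only on $Q$ and vanishing exactly at $0$, such that, with $p=\Lambda\circ w$ and for all $\chi,\chi'\in C(I;\CC^2)$,
\[
\langle\cJ\chi',(1+L)^{-1}\cJ\chi\rangle\longrightarrow\langle\sqrt p\,\chi',(1+\cL_0)^{-1}\sqrt p\,\chi\rangle\quad\text{in probability}.
\]
\end{proposition}

Let $\mathsf h(b)=1/b$ for $b\ne0$ and $\mathsf h(0)=0$, and let $(Hr)_b=\lim_m\sum_{|b'-b|\le m}\mathsf h(b-b')r_{b'}$. We use two classical facts, valid for $1<\mathsf p<\infty$. First, $H$ is bounded on $\ell^{\mathsf p}(\Z)$ (M.~Riesz). Second, if $(r_b)$ is a stationary sequence in $L^{\mathsf p}$, then the truncated sums have norm at most $C_{\mathsf p}\|r_0\|_{\mathsf p}$ and converge almost surely and in $L^{\mathsf p}$ (Cotlar \cite{Cot}). Their limit has mean zero.

Set $d_{ij}=c_{ij}-\mathbf 1_{\{\lambda_i\ne\lambda_j\}}\mathsf h(b_i-b_j)$. Then $|d_{ij}|\le C|b_i-b_j|^{-2}$ between different blocks, and $|d_{ij}|\le N_b$ within block $b$. With a family $V=(V_i)$ we associate
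\[
\rho_i=\sqrt{a_i}\,V_i,\qquad r_b^\pm=\sum_{b_i=b,\ \lambda_i=\pm}\rho_i,\qquad s_b=\sum_{b_i=b}|\rho_i|,
\]
and we write $r=(r^+,r^-)$ and $\check r=(r^-,r^+)$.

A \emph{stationary solution} at intensity $w$ is a $\Z$-stationary triple $(\omega,V,E)$ as follows. The environment $\omega$ has law $\hat\bQ_w$. The family $V$ satisfies $\|V\|^2:=\E\sum_{b_i=0}|V_i|^2<\infty$. The sequence $(E_b)$ takes values in $\CC^2$, with $E_0\in L^{3/2}$. Finally,
\begin{align}
V_i&=\sqrt{a_i}\Big(E_{b_i}^{\lambda_i}-\sum_jd_{ij}\rho_j\Big),\label{cell1}\\
E_{b+1}-E_b&=-\sum_{b'}\big(\mathsf h(b+1-b')-\mathsf h(b-b')\big)\check r_{b'}.\label{cell2}
\end{align}
By H\"older's inequality and Lemma \ref{lem:env}(2), $\|s_0\|_{3/2}\le C\|V\|$. Both series therefore converge absolutely, and their tails beyond distance $R$ have mean $O(\|V\|/R)$. In particular the equations pass to limits in law along which $\|V\|$ stays bounded.

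\begin{lemma}\label{lem:cell}
There is a continuous $\Lambda:\R_+\to\R_+$, vanishing exactly at $0$, such that every stationary solution at intensity $w$ satisfies $\E r_0=\Lambda(w)\,\E E_0$.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:cell}}
Since $\hat\bQ_w$ is ergodic, almost all ergodic components of a stationary solution are stationary solutions. So it suffices to consider ergodic ones. Put $\xi=\E E_0$ and $\varrho=\E r_0$. By \eqref{cell2}, the sequence $E+H\check r$ is constant, so $E=\xi-H\check r$.

\emph{Step 1: an energy identity.} We claim that
\begin{equation}\label{energy}
\|V\|^2=\overline{\varrho^+}\,\xi^++\varrho^-\,\overline{\xi^-}.
\end{equation}
Let $\chi\in C_c^\infty(-1,1)$ be even with integral $1$, and put $\chi_b=\chi(b/R)$. Multiply \eqref{cell1} by $\chi_{b_i}\bar V_i$, conjugate the equations with $\lambda_i=-$, and sum. Since $\bar d_{ji}=-d_{ij}$, we get
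\[
\sum_i\chi_{b_i}|V_i|^2=\sum_b\chi_b\big(\overline{r_b^+}\xi^++r_b^-\overline{\xi^-}\big)-T_1-T_2,
\]
where
\[
T_1=\sum_{\lambda_i=+,\ \lambda_j=-}(\chi_{b_i}-\chi_{b_j})d_{ij}\bar\rho_i\rho_j,\qquad
T_2=\lim_{m\to\infty}\sum_{\substack{|b|,|b'|\le m\\ b\ne b'}}\frac{\chi_b-\chi_{b'}}{b-b'}\,\overline{r_b^+}\,r_{b'}^- .
\]
By the ergodic theorem, it is enough to show that $T_1/R$ and $T_2/R$ tend to $0$ in probability.

The sequence $\tilde s_b=\sum_{b'\ne b}|b-b'|^{-3/2}s_{b'}$ is stationary and in $L^{3/2}$. Use $|\chi_b-\chi_{b'}|\le C(|b-b'|/R)^{1/2}$, the Cauchy--Schwarz inequality and $\|\cdot\|_{\ell^2}\le\|\cdot\|_{\ell^{3/2}}$. Almost surely,
\[
|T_1|\le CR^{-1/2}\sum_{|b|\le R}s_b\tilde s_b=O(R^{-1/2+4/3})=o(R).
\]

For $T_2$, fix $A>2$. By the ergodic theorem, the terms with $|b|,|b'|\le AR$ contribute to $T_2/R$ an amount converging to
\[
\overline{\varrho^+}\varrho^-\iint_{[-A,A]^2}\frac{\chi(x)-\chi(y)}{x-y}\,\dd x\,\dd y .
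\]
(The missing diagonal is $O(R^{-2}\sum_{|b|\le R}s_b^2)=O(R^{-2/3})$.) This integral vanishes because $\chi$ is even. In the other terms one index, say $b$, satisfies $|b|\le R$, and the sum over the other index is
\[
\sum_{|b'|>AR}\frac{r_{b'}}{b-b'}=-\sum_{|b'|>AR}\frac{r_{b'}}{b'}+O\Big(R\sum_{|b'|>AR}\frac{s_{b'}}{b'^2}\Big),
\]
uniformly in $b$. The first term is the tail of an almost surely convergent series. The second has mean $O(1/A)$. As $R^{-1}\sum_{|b|\le R}s_b$ converges, letting $R\to\infty$ and then $A\to\infty$ proves \eqref{energy}.

\emph{Step 2: existence.} Fix $\xi\in\CC^2$. Consider the Hilbert space of shift-equivariant functions $V(\omega)$ with norm $\|V\|$. Define $L^{(m)}$ by keeping only the entries of $L$ for which $|b_i-b_j|\le m$ and both blocks satisfy $N_b+A_b\le m$. This operator is bounded, and it is skew-adjoint by stationarity. So the vectors $(1+L^{(m)})^{-1}(\sqrt{a_i}\,\xi^{\lambda_i})_i$ have norm at most $|\xi|(\E A_0)^{1/2}$. Let $V$ be a weak limit point.

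For any element of the space, write $(LV)_i=\sqrt{a_i}\,\big(\sum_jd_{ij}\rho_j+(H\check r)^{\lambda_i}_{b_i}\big)$. By Cotlar's theorem and Lemma \ref{lem:env}(2), $L^{(m)}V\to LV$ in $L^1$. For the same reasons, $L^{(m)}V'\to LV'$ in the Hilbert norm whenever the coordinates of $V'$ are uniformly bounded. Testing the truncated equation against such $V'$ gives
\[
\langle V',\sqrt a\,\xi-V\rangle=-\langle LV',V\rangle=\lim_m\langle V',L^{(m)}V\rangle=\langle V',LV\rangle .
\]
Hence $(\omega,V,\xi-H\check r)$ is a stationary solution with $\E E_0=\xi$, and it is a function of $\omega$.

\emph{Step 3: the effective coefficient.} Take any ergodic solution, and subtract the solution of Step 2 with the same $\xi$. The difference is an ergodic solution with $\xi=0$, so it vanishes by \eqref{energy}. Thus $\varrho=\mathsf a\xi$ for a $2\times2$ matrix $\mathsf a=\mathsf a(w)$.

The right side of \eqref{energy} is real for every $\xi$. So the diagonal of $\mathsf a$ is real and $\mathsf a_{21}=-\bar{\mathsf a}_{12}$. Reversing all signs conjugates $d_{ij}$ and preserves $\hat\bQ_w$. It turns a solution $(V,E^+,E^-)$ into the solution $(\bar V,\overline{E^-},\overline{E^+})$. So $\mathsf a_{11}=\bar{\mathsf a}_{22}$ and $\mathsf a_{21}=\bar{\mathsf a}_{12}$. Therefore $\mathsf a=\Lambda(w)\,\mathrm{Id}$, with $\Lambda(w)|\xi|^2=\|V\|^2$.

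If $V=0$, then $E\equiv\xi$ and \eqref{cell1} gives $\xi^{\lambda_i}=0$ for all $i$. For $w>0$ there are sites of both signs, so $\Lambda(w)>0$. For $w=0$ there are no sites, so $\Lambda(0)=0$.

Finally, let $w_n\to w$. For the solutions with $\xi=(1,0)$, the quantities $\|V\|$, $\|r_0\|_{3/2}$ and $\|E_0\|_{3/2}$ are bounded. Any limit in law is a stationary solution at intensity $w$, and the means of $r_0$ and $E_0$ converge. Hence $\Lambda(w_n)\to\Lambda(w)$. \qed

\subsection{Proof of Proposition \ref{prop:hom}}
Write $(1+L)^{-1}\cJ\chi=\sqrt\gep\,V$, and set $E_b=\chi(\gep b)-(H\check r)_b$. Then \eqref{cell1} holds exactly, and \eqref{cell2} holds up to $o(1)$ for $0\le b\le1/\gep-1$. Since $\|(1+L)^{-1}\|\le1$, we have $\gep\,\E\sum_i|V_i|^2\le C$. By H\"older's inequality and Riesz's theorem, the functions $r^\gep(x)=r_{\lfloor x/\gep\rfloor}$ and $E^\gep(x)=E_{\lfloor x/\gep\rfloor}$ satisfy
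\begin{equation}\label{UI}
\E\int_I\big(|r^\gep|^{3/2}+|E^\gep|^{3/2}\big)\le C .
\end{equation}

Let $x$ be uniform in $I$. Along a subsequence, the following converge jointly in law: the function $r^\gep\in H^{-1}(\R)$, the point $x$, and the triple $(\omega,V,E)$ seen from $\lfloor x/\gep\rfloor$. Call the limit $(\mathbf r,x,\omega,V,E)$. By \eqref{UI}, $\mathbf r\in L^{3/2}(I;\CC^2)$. For a test function in $C_c^\infty(0,1)$, the discrete Hilbert transform converges uniformly to the continuous one. So $E^\gep$ converges jointly, as a distribution on $(0,1)$, to $\mathcal E=\chi-\cH\check{\mathbf r}$. Test against a bounded continuous function of $r^\gep$ times a test function of $x$. The uniform integrability provided by \eqref{UI} gives
\[
\mathbf r(x)=\E[r_0\mid\mathbf r,x],\qquad\mathcal E(x)=\E[E_0\mid\mathbf r,x].
\]

Given $(\mathbf r,x)$, the triple $(\omega,V,E)$ is stationary. For fixed $x$, the conditional laws of $\omega$ average to the ergodic law $\hat\bQ_{w(x)}$, so almost all of them equal it. The triple is thus conditionally a stationary solution. Lemma \ref{lem:cell} yields $\mathbf r=p\,\mathcal E$.

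By the Cauchy--Schwarz inequality, $|\mathbf r(x)|^2\le C\,\E[\sum_{b_i=0}|V_i|^2\mid\mathbf r,x]$. Hence $\mathbf r$ and $\mathcal E$ belong to $L^2(I)$ almost surely. The function $\sqrt p\,\mathcal E$ therefore solves $(1+\cL_0)\sqrt p\,\mathcal E=\sqrt p\,\chi$ in $L^2$, and
\[
\mathbf r=\sqrt p\,(1+\cL_0)^{-1}\sqrt p\,\chi .
\]
This limit is deterministic and does not depend on the subsequence. Since $\langle\cJ\chi',(1+L)^{-1}\cJ\chi\rangle=\gep\sum_b\langle\chi'(\gep b),r_b\rangle$, the proposition follows. \qed

\section{Convergence of the charge distribution: Proof of Theorem \ref{th:gas}}\label{sec:gas}

\emph{Step 1: determinants.} Let $\psi$ be holomorphic in $|z|<3$ and real on the real axis. Define
\[
D^\omega_q(\psi)=\sum_{n:\ \sum\lambda_in_i=q}\ \prod_i\big(\gep a_ie^{2\lambda_i\operatorname{Re}\psi(z_i)}\big)^{n_i}\prod_{i<j}|z_i-z_j|^{2\lambda_i\lambda_jn_in_j}.
\]
Let $q\ge0$. For $\lambda_i=+$, $\lambda_j=-$ and $0\le l<q$, put
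\[
(\mathsf M_\psi)_{ij}=\gep\sqrt{a_ia_j}\,\frac{e^{\psi(z_i)-\psi(z_j)}}{z_i-z_j},\qquad
Y_{il}=\sqrt{\gep a_i}\,e^{\psi(z_i)}z_i^l,\qquad
L_\psi=\begin{pmatrix}0&\mathsf M_\psi\\-\mathsf M_\psi^*&0\end{pmatrix}.
\]
Note that $L_0=L$. By the Cauchy--Vandermonde identity, each term of $D_q^\omega(\psi)$ is the squared modulus of a minor of $(\mathsf M_\psi\,|\,Y)$. Its rows are the occupied positive sites. Its columns are the occupied negative sites and all the columns of $Y$. The Cauchy--Binet formula and a Schur complement give
\[
D_q^\omega(\psi)=\det\begin{pmatrix}1+\mathsf M_\psi^*\mathsf M_\psi&\mathsf M_\psi^*Y\\Y^*\mathsf M_\psi&Y^*Y\end{pmatrix}
=\det(1+L_\psi)\,\det\big(Y^*(1+L_\psi)^{-1}Y\big),
\]
where in the last factor $Y$ is extended by zero to the negative sites.

\emph{Step 2: their limit.} Expand
\[
\frac{e^{\psi(z)-\psi(z')}-1}{z-z'}=\sum_{l,m\ge0}\kappa_{lm}z^lz'^m,\qquad\sum_{l,m}|\kappa_{lm}|2^{l+m}<\infty .
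\]
This writes $\mathsf M_\psi-\mathsf M_0$ and $\cM_\psi-\cM_0$ as series of rank one operators with the same coefficients. For small $\gep$, the term $(l,m)$ of the first series has trace norm at most $|\kappa_{lm}|2^{l+m}\gep\sum_ia_i$, and $\gep\sum_ia_i$ is tight. The vectors in this term are within $o(1)$ of $\cJ(x^l,0)$ and $\cJ(0,x^m)$, in probability. Likewise, the columns of $Y$ are within $o(1)$ of $\cJ(e^\psi x^l,0)$.

Truncate both series, and let $\Delta$ be the resulting skew-adjoint finite rank approximation of $L_\psi-L$. Then $\det(1+(1+L)^{-1}\Delta)$ is a polynomial in finitely many matrix elements of $(1+L)^{-1}$. The entries of $Y^*(1+L+\Delta)^{-1}Y$ are such polynomials divided by this determinant. By Proposition \ref{prop:hom}, all these matrix elements converge in probability to their continuum analogues. The limiting determinant is nonzero by skew-adjointness. All the inverses involved have norm at most $1$, so the trace norm bound allows us to remove the truncation. We conclude that
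\begin{equation}\label{detconv}
D_q^\omega(\psi)/D_0^\omega(0)\longrightarrow D_q(\psi)\quad\text{in probability}.
\end{equation}
The law of $\omega$ is invariant under sign reversal, so \eqref{detconv} also holds for $q<0$.

\emph{Step 3: the reference gas.} Since $\psi$ is real on $I$, we have $\operatorname{Re}\psi(z_i)=\psi(\gep y_i)+O(\gep^2)$. The number of sites is $O(1/\gep)$ in probability. Hence Lemma \ref{lem:env}(1) and \eqref{detconv} give, in probability,
\begin{equation}\label{laplace}
\frac{\bE_t^0\big[\mathbf 1_{\{\nu(I)=q\}}e^{2\langle\psi,\nu\rangle}\mid\omega\big]}{\bP_t^0(\nu(I)=0\mid\omega)}\longrightarrow e^{-c_\infty q^2}D_q(\psi+qU).
\end{equation}
Take $\psi=0$ and sum over $|q|\le A$, for $A$ large. The total charge is tight by Lemma \ref{lem:tight}. It follows that $Z^0=\sum_qe^{-c_\infty q^2}D_q(qU)$ is finite, and that $\bP_t^0(\nu(I)=0\mid\omega)\to1/Z^0$ in probability.

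Let $\psi$ range over the span of $U,1,x,\dots,x^m$. Along subsequences, \eqref{laplace} holds almost surely on any given countable dense subset of this space. We apply the continuity theorem for Laplace transforms in each charge sector. It shows that the conditional laws of the corresponding linear statistics converge in probability to a deterministic limit, whose Laplace transform is given by \eqref{laplace} divided by $Z^0$. The unconditional laws have the same limit.

A distribution supported in $I$ is determined by its moments. With Lemma \ref{lem:tight}, this shows that $\bP_t^0$ converges in $H^{-r}$ to a law $\bP^0$. Put $h^0(\nu,\nu)=c_\infty q^2-2q\langle U,\nu\rangle$. The measure $\mathfrak m_q=Z^0\mathbf 1_{\{\nu(I)=q\}}e^{h^0(\nu,\nu)}\bP^0$ has Laplace transform $D_q$. This proves the theorem for $K_t^0$.

\emph{Step 4: a general kernel.} Let $\bP_t=\bP[K_t,e^tw_t]$. Its density with respect to $\bP_t^0$ is $Z_t^{-1}e^{-(K_t-K_t^0)(\nu,\nu)}$. By \eqref{hcont}, the form $K_t-K_t^0$ converges to the continuous form $h-h^0$, uniformly on bounded subsets of $H^{-\sigma/2}$. So for every bounded continuous $F$ with bounded support in this space,
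\[
Z_t\,\bE_t[F]\longrightarrow\bE^0\big[Fe^{-(h-h^0)(\nu,\nu)}\big].
\]
The laws $\bP_t$ are tight by Lemma \ref{lem:tight}. Letting $F\uparrow1$, we see that $Z_t$ converges to $\bE^0[e^{-(h-h^0)(\nu,\nu)}]$, and that this number is finite. Hence $\bP_t$ converges to \eqref{limitlaw}. By tightness, the convergence holds in $H^{-r}$ for every $r>1$. \qed

\section{Convergence of the Sine-Gordon measure: Proof of Theorem \ref{th:main}}\label{sec:main}

Let $w_t=|\alpha|ge^{k(0)+h_t(x,x)}$, which converges uniformly. Let $\Psi_t^{(s)}$ be the characteristic function of $\bP[K_t-K_s,e^tw_t]$. The increment $X_t-X_s$ is independent of $\cF_s$, so \eqref{SG} gives
\begin{equation}\label{density}
\frac{\dd\PP_{\alpha,\sqrt2,t}}{\dd\PP}\Big|_{\cF_s}=\frac{\Psi_t^{(s)}(\sqrt2X_s+\theta_\alpha)}{\E\,\Psi_t^{(s)}(\sqrt2X_s+\theta_\alpha)} .
\end{equation}
By Assumption \ref{ass} and Theorem \ref{th:gas}, $\Psi_t^{(s)}(\theta)$ converges for smooth $\theta$. By Lemmas \ref{lem:apriori}(3) and \ref{lem:tight}, the convergence extends to all of $H^{1/2}(I)$. The limit $\Psi^{(s)}$ is continuous and takes values in $(0,1]$. Since $X_s\in H^1(I)$ almost surely, the densities \eqref{density} converge boundedly to a positive limit. The limit laws on the $\cF_s$ are consistent, so they extend to a probability measure $\PP_\alpha$ on the canonical space.

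It remains to show that $\PP_\alpha$ is not Gaussian when $\alpha g\not\equiv0$. Write $\Psi=\Psi^{(0)}$. Let $Y=\sum_j\langle X_{s_j},f_j\rangle$ be a finite sum with $f_j\in L^2(I)$, and let $\theta=\sqrt2\sum_jK_{s_j}f_j$. The Cameron--Martin formula and a passage to the limit give
\[
\E_\alpha[e^Y]=e^{\frac12\E[Y^2]}\,\Psi(\theta_\alpha+\theta)/\Psi(\theta_\alpha).
\]
Such functions $\theta$ are dense in $H^{1/2}(I)$. Indeed, if $\rho\in H^{-1/2}(\R)$ is supported in $I$ and annihilates them, then $K(\rho,\rho)=\lim_sK_s(\rho,\rho)=0$, so $\rho=0$ by admissibility.

If $\PP_\alpha$ were Gaussian, $c\mapsto\ln\Psi(\theta_\alpha+c\theta)$ would be a polynomial of degree at most two for all these $\theta$. By continuity the same would hold for $\theta=1$. That function is $2\pi$-periodic, so it would be constant, and the total charge would vanish almost surely. But $p=\Lambda\circ w$ is not almost everywhere zero, so $\mathfrak m_1$ has mass
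\[
D_1(0)=\langle e_0,(1+\cL_0)^{-1}e_0\rangle=\|(1+\cL_0)^{-1}e_0\|_2^2>0 .
\]
This is a contradiction. \qed

\section{Freezing beyond the threshold: Proof of Theorem \ref{th:super}}\label{sec:super}

Let $\varphi=\beta X_t$, $\mathcal C_t=\beta^2K_t$, $\mathcal C=\beta^2K$ and $v=|\alpha|ge^{\beta^2t/2}$. Let $\Psi_t$ be the characteristic function of $\bP[\mathcal C_t/2,v]$. For large $t$ we have $\E_{\alpha,\beta,t}[e^Y]=e^{\E[Y^2]/2}\Psi_t(\theta+\theta_\alpha)/\Psi_t(\theta_\alpha)$. So it suffices to prove that, for smooth $\theta$,
\begin{equation}\label{theta}
\Psi_t(\theta)\longrightarrow\frac{\sum_ne^{-\frac12\|\theta-2\pi n\|^2}}{\sum_ne^{-\frac12\|2\pi n\|^2}} .
\end{equation}

\emph{Step 1: the field is almost constant.} In microscopic coordinates the intensity is of order $A=e^{(\beta^2/2-1)t}$. For a unit interval $J$, put $\mathcal E_J=\int_Jv(1-\cos\varphi)$. Jensen's inequality and sign symmetry show that the partition functions of the gas satisfy $Z_I\ge Z_JZ_{I\setminus J}$. Hence
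\[
\langle e^{\mathcal E_J}\rangle=e^{\int_Jv}\,Z_{I\setminus J}/Z_I\le1/\E[e^{-\mathcal E_J}] .
\]
We have $\E\varphi(y)^2\le Ct$ and $\E\varphi'(y)^2\le C$. So the $j$-th coefficient of $\varphi$ in the cosine basis of $J$ has variance at most $Ct/(1+j^2)$. By Hadamard's determinant inequality,
\[
\E[e^{-\mathcal E_J}]\ge\E\big[e^{-CA\int_J\varphi^2}\big]\ge\prod_{j\ge0}\Big(1+\frac{CAt}{1+j^2}\Big)^{-1/2}\ge e^{-C\sqrt{At}} .
\]
Also, Lemma \ref{lem:apriori}(2) and Jensen's inequality give $\langle\exp(c\int_J\varphi'^2)\rangle\le2$ for some $c>0$.

Cover $[0,e^t]$ by $O(e^t)$ unit intervals. With tilted probability tending to $1$, each of them satisfies $\mathcal E_J\le A^{3/4}$ and $\int_J\varphi'^2\le t^2$. In that case
\[
\sup_J\sin^2(\varphi/2)\le\int_J\sin^2(\varphi/2)+\int_J|\sin(\varphi/2)|\,|\varphi'|\le CtA^{-1/8}\longrightarrow0 .
\]
By continuity, $\varphi$ is then uniformly close to a single constant $2\pi n$.

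\emph{Step 2: the law of the constant.} We return to macroscopic coordinates. By Lemma \ref{lem:apriori}(2), $\int_I\varphi f$ is sub-Gaussian under the tilted law, uniformly in $t$, for each $f\in L^2(I)$. Along a subsequence, the law of $n$ thus converges to a sub-Gaussian law $(p_n)$. Let $(\cdot,\cdot)$ be the Cameron--Martin scalar product, so that $(1,\mathcal Cf)=\int f$. The same lemma gives, for $f\in C_c^\infty(0,1)$,
\[
\Psi_t(\mathcal C_tf)\longrightarrow F(\mathcal Cf),\qquad\text{where}\quad F(\theta)=\sum_np_ne^{2\pi n(1,\theta)-\frac12\|\theta\|^2}.
\]
The function $F$ is continuous on $H^{1/2}(I)$, and the functions $\mathcal Cf$ are dense in that space.

Since $\hat Q(0)>0$, the Fourier transform of $\mathcal C_t$ is at least $c/(1+|\xi|)$ for $|\xi|\le e^{t/2}$. For a smooth compactly supported function, the higher frequencies have an $L^2$ norm smaller than any power of $e^{-t}$. Extending functions from $I$ to $\R$, we deduce that $\limsup_t\|\theta_t\|_*\le C\|\theta\|_{H^{1/2}(I)}$ whenever $\theta_t\to\theta$ in $C^\infty(I)$. Apply this to $\theta-\mathcal C_tf$ and use Lemma \ref{lem:apriori}(3). We get $\Psi_t(\theta)\to F(\theta)$ for every smooth $\theta$.

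Charges are integers, so the function
\[
c\longmapsto F(c)=\sum_np_ne^{\frac12\|2\pi n\|^2}e^{-\frac12\|c-2\pi n\|^2}
\]
of the constant $c$ is $2\pi$-periodic. By uniqueness of Laplace transforms, $p_ne^{\|2\pi n\|^2/2}$ does not depend on $n$. This identifies every subsequential limit and proves \eqref{theta}. \qed

\end{document}
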